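\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\dlog}{d\log}

\begin{document}

\title{Effective complements on Fano varieties}
\author{Claude}
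\date{Autonomous unpublished manuscript}
\maketitle

An {\it $N$-complement} of a Fano variety $X$ is a divisor $D\in|-NK_X|$ such that $(X,\frac1N D)$ is log canonical. Shokurov conjectured that every klt Fano variety has a complement whose index $N$ is bounded in terms of the dimension \cite{shok}, and Birkar proved this \cite{bir19}. The proof gives no value for the bound. Sharp bounds are known for surface pairs with standard coefficients and for non-exceptional 3--folds \cite{log}. As far as we know, no explicit bound is available in arbitrary dimension, even for the first $m$ with $|-mK_X|\neq\emptyset$.

Weighted hypersurfaces show that the bound must be large. The list of Johnson and Koll\'ar \cite{jk} contains a 3--fold with $|-mK_X|=\emptyset$ for all $0<m<407$, and they point out that such examples bear on Shokurov's conjecture. In every dimension $n\geq 2$, Totaro \cite{tot} found a Fano hypersurface with no tiger for which $|-mK_X|=\emptyset$ for all $0<m\leq 2^{2^{n-1}}$.

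We show that no Fano variety is much worse than these hypersurfaces. There are three results. In all of them $c$ is an absolute constant.

First, an ample Weil divisor can have a very small Seshadri constant only if some valuation has very small log discrepancy (\ref{weil.thm}). This is a quantitative theorem of the kind proved in \cite{bir23}.

Second, if a klt Fano $n$-fold has no tiger, then $|-mK_X|$ is birational for every $m\geq 2^{cn^32^n}$ (\ref{tiger.thm}). The same bound holds for pluricanonical maps of klt pairs of general type. By Totaro's examples the factor $2^n$ is optimal in both cases.

Third, and this is the main result, every klt Fano $n$-fold has an $N$-complement with
$$
N\leq 2^{2^{cn}}
$$
(\ref{main.thm}). Thus the optimal bound in Birkar's theorem is doubly exponential in the dimension.

For toric varieties, doubly exponential bounds come from simultaneous Diophantine approximation; the idea goes back to \cite{hen}. The new ingredient here is a Dirichlet approximation theorem for log canonical places on an arbitrary variety, with a bound that is linear in the volume (\ref{approx.thm}). We apply it to subvarieties supplied by the successive minima of \cite{ai}. The induction on the dimension follows the plan of \cite{ps01, ps09, bir19}, and the passage from volumes to gaps in (\ref{gap.prop}) follows \cite{hmx}, but the boundedness theorems of these papers are not used. A different method \cite{jiao, bdy} bounds the volumes of $\epsilon$-lc Fano varieties by the optimal power of $1/\epsilon$, with constants that come from boundedness theorems.

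\begin{defn}\label{basic.defn}
We work over $\C$ and use the terminology of \cite{km}. Log discrepancies are denoted by $A$. The letter $c$ denotes a positive absolute constant, not always the same one. Its value can be read off from the proofs.

The {\it standard} coefficients are $1$ and the numbers $1-\frac1r$ for $r=1,2,\dots$. An {\it $N$-complement} of a pair $(X,B)$ is a divisor $B^+\geq B$ such that $(X,B^+)$ is lc and $N(K_X+B^+)\sim 0$. A {\it tiger} is an effective divisor $D\simq -(K_X+B)$ such that $(X,B+D)$ is not klt.

A projective pair $(X,B)$ is of {\it Fano type} if there is a klt pair $(X,\Gamma)$ with $\Gamma\geq B$, $K_X+\Gamma\simq 0$ and $\Gamma-B$ big. The relative notion is defined in the same way. After a small modification $X$ is then a Mori dream space \cite{bchm}, and we make such modifications without comment. An $N$-complement on the outcome of a $-(K_X+B)$-MMP pulls back crepantly to an $N$-complement of $(X,B)$.

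Let $N_n$ be the smallest number such that every Fano type pair of dimension $\leq n$ with standard coefficients has an $N$-complement for some $N\leq N_n$. Thus $N_0=1$.

For a $\Q$-divisor $L$ put $\Delta_L=\sum_P(1-\frac1{r_P})P$, where $r_P$ is the denominator of the coefficient of $P$ in $L$. If $L$ is nef, $\sigma(L)$ denotes its Seshadri constant at a very general point. We use the following consequence of Kawamata--Viehweg vanishing \cite{ekl}.

(\ref{basic.defn}.1) If $W$ is smooth and projective, $L$ is nef with simple normal crossing (snc) fractional part, and $\sigma(L)>2\dim W$, then $|K_W+\lceil L\rceil|$ is birational.
\end{defn}

\begin{say}[Valuations and forms]\label{val.say}{\ }

Let $\K$ be a function field of dimension $k$. Unless we say otherwise, a {\it valuation} is $w=\lambda\ord_E$, where $E$ is a prime divisor on a model of $\K$ and $\lambda\geq 0$ is rational. It is {\it integral} if $\lambda\in\Z$. A {\it divisor on $\K$} is a $\Q$-Cartier divisor $D$ on a projective model, up to pull back. It is determined by the numbers $w(D)$. The maximum of two nef divisors is nef, since on a suitable model it exceeds them by effective divisors with disjoint supports.

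For a rational $k$-form $\eta$ put $A_\eta(w)=\lambda(1+\ord_E\eta)$. The same formula applies to a multivalued form, that is, a root of a rational pluricanonical form. If $\alpha$ is a top degree form of a subfield, then $A_\alpha(w)$ is computed from the restriction of $w$.

Let $g_1,\dots,g_k$ be a transcendence basis of $\K$. The form $\dlog g_1\wedge\dots\wedge\dlog g_k$ has $A(w)\geq 0$. Equality holds iff $w$ is a monomial valuation on $\C(g_1,\dots,g_k)$, and then we say that $w$ is {\it monomial in $g$}. In this case the $\dlog g_i$ form a basis of the logarithmic 1-forms at the generic point of $E$. So, with $\partial_i=g_i\,\partial/\partial g_i$,
$$
w(\partial_if)\geq w(f),\quad\mbox{with equality for some $i$ if $w(f)\neq0$.}
\eqno{(\ref{val.say}.1)}
$$

Let $t$ be a new variable. For a valuation $v$ of $\K(t)$ we have $A_{\eta\wedge\dlog t}(v)\geq A_\eta(v|_{\K})$. Equality holds for the extension
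$$
\tilde w\bigl(\textstyle\sum f_jt^j\bigr)=\min_j\bigl(w(f_j)+j\bigr)
$$
of a valuation $w$ of $\K$. If $b$ is integral, then $\tilde b$ is the order along a prime divisor $E_b$ of dimension $k$. For $f\in\K^*$ let $\bar f\in\C(E_b)$ be the residue of $ft^{-b(f)}$. These residues generate $\C(E_b)$, and $b$ is monomial in $g$ iff the $\bar g_i$ are algebraically independent.
\end{say}

\begin{say}[The setting for approximation]\label{set.say}{\ }

Until the end of (\ref{approx.thm}) we fix a smooth projective variety $W$ of dimension $k$ with function field $\K$, a rational $k$-form $\eta$ and an effective $\Q$-divisor $G$ on $W$. Put $R_a=H^0(W,\lfloor aG\rfloor)\subset\K$. We make two assumptions.
\begin{enumerate}
\item The zeros and poles of $\eta$ lie in $\supp G$, and $|A_\eta(P)|\leq\ord_PG$ for every component $P$ of $G$.
\item $R_1$ contains a transcendence basis $h_1,\dots,h_k$ of $\K$.
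\end{enumerate}
By (1), if $f_1,\dots,f_k\in R_a$ then $df_1\wedge\dots\wedge df_k/\eta\in R_{ka+1}$.

For a divisor $D$ on $\K$, or on $\K(t)$, we write $D\preceq aG$ if the inequality $\leq$ holds along every prime divisor of $W$, or of $W\times\mathbb G_m$. A nef divisor $\N\geq0$ on $\K(t)$ is {\it adapted} to an integral valuation $b$ if $\tilde b(\N)=0$ and $\sigma(\N|_{E_b})\geq1$.
\end{say}

The first lemma is a valuative form of the Ohsawa--Takegoshi theorem.

\begin{lem}\label{lift.lem}
Let $\N\preceq aG$ be adapted to $b$, and let $D\preceq G$ be a nef divisor on $\K$. Put $a'=(2k+1)a+2$. Then $\C(E_b)$ is generated by the residues of those nonzero $f\in R_{a'}$ that satisfy
$$
A_{f\eta}(b)+b(D)\leq A_{f\eta}(w)+w(D)+(2k+1)\tilde w(\N)\quad\mbox{for every $w$.}
\eqno{(\ref{lift.lem}.1)}
$$
In particular, the values of $b$ on $R_{a'}$ generate its value group.
\end{lem}

Proof. Put $\N'=D-b(D)\dv t+(2k+1)\N$ and $E=E_b$. Take a smooth model $\mathcal W$, projective over $W\times\mathbb A^1$, on which $E+\N'$ has snc support. The divisor $\N'$ is nef, its coefficient along $E$ is $0$, and $\sigma(\N'|_E)>2k$. Hence it is also big over $\mathbb A^1$. By Kawamata--Viehweg vanishing,
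$$
H^0(\mathcal W,K_{\mathcal W}+E+\lceil\N'\rceil)\to H^0(E,K_E+\lceil\N'|_E\rceil)
$$
is onto. The target defines a birational map by (\ref{basic.defn}.1).

Let $\Omega$ be a form in the source. Then $A_\Omega(v)+v(\N')\geq0$ for every $v$ with center on $\mathcal W$, and the inequality is strict at the prime divisors of $W\times\mathbb G_m$. The strict inequality shows that $\Omega=(\sum f_jt^j)\,\eta\wedge\dlog t$ with $f_j\in R_{a'}$. Taking $v=\tilde w$ gives
$$
A_{f_j\eta}(w)+j+w(D)-b(D)+(2k+1)\tilde w(\N)\geq0 .
$$
The residue of $\Omega$ along $E$ is a fixed form times the sum of those $\bar f_j$ for which $j=-A_{f_j\eta}(b)$. These $f_j$ satisfy (\ref{lift.lem}.1), which proves the first claim.

If an integer $r$ divides all values of $b$ on $R_{a'}$, then multiplying $t$ by an $r$th root of unity acts trivially on $\C(E)$. So $r$ divides every value of $b$.\qed
\medskip

Next we construct adapted divisors for log canonical places. The construction is an algebraic counterpart of the positivity of relative Bergman kernels \cite{bp}.

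\begin{lem}\label{adapt.lem}
Let $\omega=q^{-1/m}\eta$ with $q\in R_m$. Assume that $A_\omega\geq0$, and that $w(h_1)\neq0$ for every nontrivial $w$ with $A_\omega(w)=0$. Let $b$ be a nontrivial integral valuation with $A_\omega(b)=0$. Then some $\N\preceq(k+2)G$ is adapted to $b$.
\end{lem}

Proof. Put $\K_i=\C(t,h_1,\dots,h_i)$. The residue field $\kappa_i$ of $\tilde b$ on $\K_i$ has transcendence degree $i$. Choose $\phi_i\in\K_{i-1}[h_i]$ of least degree among the polynomials of value $0$ whose residue $\bar\phi_i$ is transcendental over $\kappa_{i-1}$. Write $\partial\phi_i/\partial h_i=t^{r_i}\psi_i$ with $\tilde b(\psi_i)=0$. By minimality, $\bar\psi_i$ is algebraic over $\kappa_{i-1}$. Put
\begin{align*}
\alpha_i&=t^{r_1+\dots+r_i}\,\dlog t\wedge dh_1\wedge\dots\wedge dh_i\\
&=\frac{\phi_1\cdots\phi_i}{\psi_1\cdots\psi_i}\,\dlog t\wedge\dlog\phi_1\wedge\dots\wedge\dlog\phi_i .
\end{align*}
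Then $A_{\alpha_i}(\tilde b)=0$. We claim that, for $1\leq i\leq k$, there is a nef divisor $\mathcal Q_i$ on a finite extension of $\K(t)$ such that
$$
v(\mathcal Q_i)\geq-A_{\alpha_i}(v)\ \mbox{ for all $v$},\qquad \tilde b(\mathcal Q_i)=0,\qquad \mathcal Q_i\preceq(k+2)G .
\eqno{(\ref{adapt.lem}.1)}
$$
The last two conditions are meant for every extension of the valuations involved.

Write $\alpha=\alpha_i$ and $\Omega=\omega\wedge\dlog t$. Then $A_\Omega\geq0$, and a nontrivial $v$ with $A_\Omega(v)=0$ has $v(t)\neq0$ or $v(h_1)\neq0$. We use semistable reduction in codimension 1 \cite[Sec.~4]{amb}. It gives a finite extension $\K_i'$ of $\K_i$ such that, with $\K'=\K(t)\K_i'$, the extension $\K_i'\subset\K'(q^{1/m})$ has a model $\pi:\mathcal W\to\mathcal B$ with the following properties. Both varieties are smooth and projective. The map $\pi$ has connected fibers and is semistable in codimension 1. It is smooth outside an snc divisor $\Sigma\subset\mathcal B$ that contains the zeros and poles of $t$ and $h_1$.

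We may also assume that $\tilde b$ and all prime divisors of $W\times\mathbb G_m$ induce either the trivial valuation or a prime divisor on $\mathcal B$. Indeed, on a given model there are only finitely many exceptions, and we extract them before the finite base change.

By Kawamata's theorem \cite[Thm.~5]{kaw}, $\pi_*\mathcal O(K_{\mathcal W/\mathcal B})$ is locally free and nef. The Galois group of $\K'(q^{1/m})/\K'$ acts on it. Let $\mathcal V$ be the direct summand that consists of the forms $f\Omega/\alpha$ with $f\in\K'$. Define $v(\mathcal Q_i)=-\min v(f)$, where $f\Omega/\alpha$ runs through the sections of $\mathcal V$ near the center of $v$. On a suitable model of $\K'$, the sheaf $\mathcal O(\mathcal Q_i)$ is a quotient of the pull back of $\mathcal V$. So $\mathcal Q_i$ is nef.

The form $\Omega$ has only log poles, and they lie over $\Sigma$. Hence, if $\alpha_0$ is a local generator of $K_{\mathcal B}+\Sigma$, then $\Omega/\alpha_0$ is a section of $\mathcal V$. This gives $v(\mathcal Q_i)\geq-v(\alpha/\alpha_0)\geq-A_\alpha(v)$.

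For the upper bounds, let $v$ extend $\tilde b$ or $\ord_P$, where $P$ is a prime divisor of $W\times\mathbb G_m$. If $P\not\subset G$ then $A_\Omega(v)\leq1$. If $P\subset G$ then $A_\Omega(v)\leq2\ord_PG$. There are two cases.

If $v$ is trivial on $\K_i$, then it is unramified in $\K'$. Sections of $\mathcal V$ are holomorphic on the generic fiber, so $v(f)$ is an integer greater than $-A_\Omega(v)$. Thus $v(\mathcal Q_i)\leq2\ord_PG$.

Otherwise $v$ lies over a prime divisor of $\mathcal B$, and $\pi$ is semistable over its generic point. This gives
$$
v(\mathcal Q_i)\leq A_\Omega(v)-A_\alpha(v).
$$
For $\tilde b$ the right side is $0$. If $P\not\subset G$, then $t^{\pm1}$ and the $h_j$ are regular along $P$, so $A_\alpha(v)\geq1$. If $P\subset G$, then $A_\alpha(v)\geq-k\ord_PG$. This proves (\ref{adapt.lem}.1).

Let $\N$ be the maximum of $0$ and all Galois conjugates of the $\mathcal Q_i$. It is a nef divisor on $\K(t)$ that satisfies (\ref{adapt.lem}.1) for every $i$. It remains to bound $\sigma(\N|_E)$, where $E=E_b$.

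Take a smooth model on which the $\phi_j$ are morphisms, and on which $\N$ and the divisors of $t,\phi_j,\psi_j$ lie in one snc divisor. Let $C\subset E$ be a curve through a very general point $x$, and let $i$ be the first index such that $\bar\phi_i$ is not constant on $C$. Let $P\subset E\cap E'$ be a polar component of $\bar\phi_i$ that meets $C$.

Since $C$ lies in a general fiber of $(\bar\phi_1,\dots,\bar\phi_{i-1})$, these functions are algebraically independent on $P$. Hence $\phi_1,\dots,\phi_{i-1}$ and $\psi_1,\dots,\psi_i$ are units at the generic point of $P$. There $t$ vanishes along $E$, while $\phi_i$ has a pole along $E'$ only. So $\dlog t,\dlog\phi_1,\dots,\dlog\phi_i$ are part of a basis of the logarithmic 1-forms. It follows that $v=\ord_{E'}$ has $A_{\alpha_i}(v)=v(\phi_i)$, and therefore $v(\N)\geq-v(\phi_i)$.

Thus $\N|_E$ contains the polar divisor of $\bar\phi_i$ near $C$, and
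$$
\N\cdot C\geq\deg(\bar\phi_i|_C)\geq\mult_xC.\qed
$$

We can now prove the approximation theorem.

\begin{thm}\label{approx.thm}
Let $\omega$ be as in (\ref{adapt.lem}), let $b$ be a nontrivial valuation with $A_\omega(b)=0$, and let $0<\epsilon<1$. Then there are an integer
$$
1\leq j\leq(2k)^{ck}\epsilon^{-k}\vol(G)
$$
and an integral valuation $b'$, possibly trivial, such that
$$
|A_\eta(b')-jA_\eta(b)|\leq\epsilon\quad\mbox{and}\quad|b'(D)-jb(D)|\leq\epsilon
$$
for every nef divisor $D\preceq G$.
\end{thm}

Note that $D=-\frac1m\dv f$ is allowed for every nonzero $f\in R_m$.
\medskip

Proof. Below, $a$ and $\ell$ denote numbers of size at most $(2k)^c$.

{\it Step 1: a Lipschitz estimate.} Apply (\ref{adapt.lem}) and (\ref{lift.lem}) to a multiple of $b$. We get $g_1,\dots,g_k\in R_a$ such that $b$ is monomial in $g$. If $w'$ is any integral valuation that is monomial in $g$, then
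$$
\N=\textstyle\sum_i\max\bigl(0,-\dv(g_it^{-w'(g_i)})\bigr)\preceq kaG
$$
is adapted to $w'$, and $\tilde w(\N)\leq\sum_i|w(g_i)-w'(g_i)|$.

Increase $a$ so that (\ref{lift.lem}) applies to all these $\N$ with $R:=R_a$, and so that $R$ contains $J=dg_1\wedge\dots\wedge dg_k/\eta$. If $w$ is monomial in $g$, then $A_\eta(w)=\sum w(g_i)-w(J)$. Now apply (\ref{lift.lem}.1), after a common rescaling, to two valuations $w,w'$ that are monomial in $g$, in both orders. For every nef $D\preceq G$ we get
$$
|w(D)-w'(D)|,\ \ |A_\eta(w)-A_\eta(w')|\ \leq\ \ell\sup_{0\neq f\in R}|w(f)-w'(f)| .
\eqno{(\ref{approx.thm}.1)}
$$
Moreover, the values of $w$ on $R$ generate its value group.

{\it Step 2: the lattice.} Refine $b$ to a Krull valuation $\nu$ for which the $\nu(g_i)$ are linearly independent. Take a smooth model on which the divisors of the $g_i$ are snc. The center of $\nu$ is a point where the $g_i$ are monomials in local coordinates, up to units, with nonsingular exponent matrix. Multiplying the coordinates by algebraic units, we get formal coordinates $z_1,\dots,z_k$ in which the $g_i$ are monomials. Then $\nu$ maps $\K^*$ onto $\Z^k$, and $b(f)=u_0\cdot\nu(f)$ for some $u_0\in\Q^k$.

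Let $S=\nu(R\setminus0)$. Choose a basis $\{f_\alpha:\alpha\in S\}$ of $R$ such that $f_\alpha$ has leading term $z^\alpha$. Define a norm on $\R^k$ by $\|u\|=\max_{\alpha\in S}|u\cdot\alpha|$.

For $u\in\Q^k$ consider the finitely many valuations $w$ of $\K(z)$ whose restriction to $\C(z)$ is monomial with weights $u$. Put
$$
r_\alpha=f_\alpha z^{-\alpha}-1,\qquad \rho(u)=\max_w\min_\alpha w(r_\alpha).
$$
This is the largest value of a root of the characteristic polynomial of $\sum\xi_\alpha r_\alpha$ over $\C(z,\xi)$, where the $\xi_\alpha$ are indeterminates of value $0$. By the Newton polygon, $\rho$ extends to a continuous function on $\R^k$. (If all $r_\alpha$ are zero, then $\rho=+\infty$.) Let $U$ be the open set where $\rho>0$.

For rational $u\in U$ choose a $w$ that attains the maximum, and let $w_u$ be its restriction to $\K$. Then $w_u(\sum c_\alpha f_\alpha)=\min\{u\cdot\alpha:c_\alpha\neq0\}$. So Step 1 shows that the values of $w_u$ lie in $u\cdot\Z^k$, and that
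$$
|w_u(D)-w_{u'}(D)|,\ \ |A_\eta(w_u)-A_\eta(w_{u'})|\ \leq\ \ell\|u-u'\| .
\eqno{(\ref{approx.thm}.2)}
$$
The same estimate with $u=u'$ shows that $w_u$ is the only valuation of $\K$ that arises from a $w$ with all $w(r_\alpha)>0$.

Let $f\in\K^*$. It is a ratio of two elements of some $R_m$, so $u\mapsto w_u(f)$ is Lipschitz with constant $2m\ell$. By the Newton polygon, it is given at each point by one of finitely many linear functions. Hence it is continuous and piecewise linear on $U$. On an open piece its slope $\beta$ satisfies $u\cdot\beta\in u\cdot\Z^k$ for all rational $u$, so $\beta\in\Z^k$.

Write $\partial_iz^\alpha=\alpha_iz^\alpha$. The elements
$$
\frac{\partial_if_\alpha}{f_\alpha}-\alpha_i=\frac{\partial_ir_\alpha}{1+r_\alpha}
$$
lie in $\K$. Expressing $\partial_if_\alpha$ by Jacobians shows that they are ratios of elements of $R_{(2k)^c}$. By (\ref{val.say}.1), $\rho(u)$ is the minimum of their $w_u$-values. After increasing $\ell$ we obtain:

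(\ref{approx.thm}.3) At every point of $U$ we have $\rho(u)=u\cdot\beta$, where $\beta$ lies in a finite subset of $\Z^k$ and $|u'\cdot\beta|\leq\ell\|u'\|$ for all $u'$.

Finally, there are rational $u$ with positive entries, arbitrarily near $u_0$, that order a given finite set of exponents as $\nu$ does. For a large enough finite set, such a $u$ lies in $U$, and $w_u$ is the monomial valuation of $\C[[z]]$ with weights $u$. These valuations converge to $b$. So (\ref{approx.thm}.2) remains true for $u'=u_0$, with $b$ in place of $w_{u'}$.

{\it Step 3: approximation.} Choose $\beta_1,\dots,\beta_k\in S$ with maximal $|\det(\beta_i)|$. By Cramer's rule, $\|u\|\leq k\max_i|u\cdot\beta_i|$. The determinant is the index of the value group of $\C(f_{\beta_1},\dots,f_{\beta_k})$ under $\nu$. So it is at most the degree of $\K$ over this field, which is at most $\vol(aG)$.

Put $\epsilon'=\epsilon/4\ell$. By Minkowski's theorem on linear forms there is a nonzero $(j,x)\in\Z\times\Z^k$ with
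$$
0\leq j\leq(k/\epsilon')^k\vol(aG)\quad\mbox{and}\quad\|x-ju_0\|\leq\epsilon' .
$$
Here $j\neq0$, since a nonzero integral vector has norm at least $1$. Choose a rational $u\in U$ with $j\|u-u_0\|\leq\epsilon'$, and put $u_s=(1-s)ju+sx$.

We claim that $u_s\in U$ for $0\leq s<1$. Otherwise let $s_0<1$ be the first zero of $\rho(u_s)$. By (\ref{approx.thm}.3) there is a $\beta\in\Z^k$ with $u_{s_0}\cdot\beta=0$ and $u_s\cdot\beta>0$ for some $s<s_0$. Then
$$
0>x\cdot\beta=(1-s_0)(x-ju)\cdot\beta\geq-2\ell\epsilon'>-1 .
$$
This is impossible, since $x\cdot\beta$ is an integer.

Define $b'(f)=\lim_{s\to1}w_{u_s}(f)$. The limit has the form $x\cdot\beta$ with $\beta\in\Z^k$. So $b'$ has integer values and is monomial in $g$, hence it is an integral valuation. The required inequalities follow from (\ref{approx.thm}.2), applied first to $u_s$ and $ju$ and then to $u$ and $u_0$.\qed
\medskip

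This leads to our first main result. Braces denote the fractional part.

\begin{thm}\label{weil.thm}
Let $(X,\Delta)$ be a projective klt pair of dimension $n\geq1$. Let $L$ be an ample $\Q$-divisor such that $\Delta\geq\Delta_L$ and $2L-(K_X+\Delta)$ is ample. Let $0<\epsilon,\theta<1$ and put
$$
\Theta_n(\epsilon)=(2n/\epsilon)^{cn^22^n}.
$$
Then one of the following holds.
\begin{enumerate}
\item $\sigma(L)\geq\bigl(\theta/\Theta_n(\epsilon)\bigr)^2$.
\item There is an integral valuation $w$ with $A_{X,\Delta}(w)\leq\epsilon$ and $0<\{w(L)\}\leq\theta$.
\end{enumerate}
In either case, $|\lfloor mL\rfloor|$ is birational for $m\geq2+2n/\sigma(L)$.
\end{thm}

Proof. For the last claim, apply (\ref{basic.defn}.1) to the pull back of $mL-(K_X+\Delta)$ on a log resolution, and note that $\lceil mL-\Delta\rceil\leq\lfloor mL\rfloor$.

Adding a general ample divisor to $\Delta$, we may assume that $K_X+\Delta\simq2L$. This can be done so that log discrepancies are at worst halved, so we look for a $w$ with $A_{X,\Delta}(w)\leq\epsilon/2$.

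{\it Step 1: the cone.} Let $p:Y\to X$ be the $\mathbb P^1$-fibration obtained by adding a section at infinity $\Lambda$ to $\operatorname{Spec}_X\bigoplus_{i\geq0}\mathcal O_X(\lfloor iL\rfloor)y^i$. Let $X_0$ be the zero section and put $d=n+1$. Then $\Lambda$ is semiample and big, and
$$
\dv y=X_0-\Lambda+p^*L,\qquad K_Y+X_0+\Lambda=p^*(K_X+\Delta_L).
$$
Put $\Delta_Y=X_0+\Lambda+p^*(\Delta-\Delta_L)\geq0$, so that $K_Y+\Delta_Y\simq2p^*L$.

Write $\sigma=\sigma(\Lambda)$. For a curve $C\subset X$ we have $\Lambda^2\cdot p^{-1}(C)=L\cdot C$, so $\sigma(L)\geq\sigma^2$. We may therefore assume that $\sigma\Theta_n(\epsilon)<\theta$.

Put $m=\lceil4d/\sigma\rceil$. Note that $K_Y+\Delta_Y-\Lambda+2X_0\simq\Lambda$. Applying (\ref{basic.defn}.1) on a log resolution, to $(m-1)\Lambda$ and to $m\Lambda$, we get the following.
\begin{enumerate}
\item[(a)] The space $\mathcal H=H^0(Y,m\Lambda-X_0)$ defines a birational map.
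\item[(b)] There is a nonzero $d$-form $\eta_0$ that is holomorphic on a resolution of $Y\setminus\Lambda$ and satisfies $A_{\eta_0}(v)\geq-mv(\Lambda)$ for all $v$.
\end{enumerate}

Choose a nonzero homogeneous element $q=q_Xy^i\in\mathcal H$, where $q_X\in\C(X)$ and $i\geq1$. The divisor $D_X=\frac2i(\dv q_X+iL)$ is effective and $\Q$-linearly equivalent to $K_X+\Delta$. Let $\omega_X$ be a multivalued form with divisor $D_X-\Delta$, and put $\omega=\omega_X\wedge\dlog y$. Then $\dv\omega=p^*D_X-\Delta_Y$, and
$$
A_\omega(v)\geq A_{X,\Delta}(v|_{\C(X)}),\qquad A_\omega(v)\geq A_{Y,\Delta_Y}(v).
\eqno{(\ref{weil.thm}.3)}
$$
Thus $A_\omega\geq0$, with equality only for multiples of $\ord_{X_0}$ and $\ord_\Lambda$. The multivalued function $q^2\eta_0/\omega$ has poles bounded by $3m\Lambda$.

{\it Step 2: choosing a subvariety.} Let $x\in Y$ be very general. Let $\Bs(t)$ be the intersection of the effective $\Q$-divisors $\simq\Lambda$ that have multiplicity $>t$ at $x$. Put
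$$
e_i=\inf\{t:\dim_x\Bs(t)\geq i\}\quad\mbox{for $1\leq i\leq d$},\qquad e_{d+1}=\infty .
$$
We use two known facts. By \cite{ai}, $e_1=\sigma$ and $\Lambda^d\leq d!\,e_1\cdots e_d$. By the differentiation lemma \cite{ekl, nak, ai}, an effective divisor $\simq\Lambda$ with multiplicity $>t'>t$ at $x$ has multiplicity $\geq t'-t$ along every component of $\Bs(t)$ through $x$.

Put $\lambda=(2n/\epsilon)^{c_1n}$, where $c_1$ is a large absolute constant, and
$$
v_i=\prod_{l\leq i}(e_l/\sigma),\qquad T_i=\lambda v_i^{1+1/i}.
$$
Let $k$ be the first index with $e_{k+1}>\sigma T_k$. For $i<k$ we have $v_{i+1}\leq\lambda v_i^{2+1/i}$. By induction, $\log v_i\leq(i2^{i-1}-1)\log\lambda$ for $i\leq k$. Hence
$$
T_k\leq\lambda^{(d+1)2^d}\leq\Theta_n(\epsilon).
$$

Let $F$ be a $k$-dimensional component of $\Bs(2e_k)$ through $x$. For $i=d,d-1,\dots,k+1$ we can successively choose divisors $\simq\Lambda$ with multiplicity $>e_i/2$ at $x$ that meet properly near $x$. They have multiplicity $\geq e_i/4$ along $F$. B\'ezout's theorem gives $\Lambda^k\cdot F\leq4^dd!\,e_1\cdots e_k$, so
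$$
V:=(m\Lambda)^k\cdot F\leq(20d^2)^dv_k .
\eqno{(\ref{weil.thm}.4)}
$$

If $k<d$, then $F$ is a component of $\Bs(e_{k+1}/2)$, and the divisors that define this locus have multiplicity $\geq e_{k+1}/4$ along $F$. By tie breaking \cite[8.7.1]{kol}, there is an effective $\Psi\simq c'\Lambda$ with $c'\leq5d/e_{k+1}$ such that $(Y,\Delta_Y+\Psi)$ is lc at the generic point of $F$, with a unique lc place $E$ over it.

Since $x$ is very general, we may take $F$ to be the general member of a family $\mathcal F\to T$ of subvarieties with these properties, where $\mathcal F\to Y$ is dominant and generically finite. Dividing by a top degree form on $T$, we regard $\omega$ and $\eta_0$ as forms on $F$. This does not change their log discrepancies along horizontal divisors.

{\it Step 3: adjunction.} Let $F^\nu$ be the normalization and put $H=m\Lambda|_{F^\nu}$. Fix a rational number $\delta$ with $2/T_k\leq\delta\leq3/T_k$. We claim that
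$$
(K_{F^\nu}+\red H)\cdot H^{k-1}\leq\delta V,\qquad
\sum_{P\subset H}A_\omega(P)\,P\cdot H^{k-1}\leq\delta V .
\eqno{(\ref{weil.thm}.5)}
$$

For $k<d$ we use Kawamata's adjunction formula \cite[8.6.1]{kol}:
$$
(K_Y+\Delta_Y+\Psi)|_{F^\nu}\simq K_{F^\nu}+B_F+J_F .
$$
Here $J_F$ is the push forward of a nef divisor and $B_F\geq0$ is the discriminant of $E\to F^\nu$. For $k=d$ take $\Psi=J_F=0$ and $B_F=\Delta_Y$. In both cases
$$
(K_{F^\nu}+B_F)\cdot H^{k-1}\leq\tfrac1m(2+5d/e_{k+1})V\leq\delta V .
$$
Since $\dv\omega\simq K_{F^\nu}$, it is enough to show that a prime divisor $P\subset F^\nu$ has coefficient $\geq1-A_\omega(P)$ in $B_F$, and coefficient $\geq1$ if $P\subset H$. This is clear for $k=d$.

Let $k<d$, and let $\xi\in Y$ be the image of the generic point of $P$. Let $D\geq0$ be a $\Q$-Cartier divisor, not containing $F$, such that $(Y,\Delta_Y+D)$ is not klt at $\xi$. On a log resolution, the non-klt locus of $\Delta_Y+\Psi+D$ is connected over $\xi$ \cite[5.48]{km}. It contains $E$ and another divisor with center through $\xi$. The fiber of $E\to F^\nu$ over the generic point of $P$ is open and closed in the fiber of $E$ over $\xi$, so it meets another non-klt divisor. Therefore $P$ has coefficient $\geq1$ in $B_F+D|_{F^\nu}$.

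If $P\subset H$, take $D=0$. If $A_\omega(P)<1$, then $P$ comes from one of finitely many divisors $\mathcal P$ on the normalization of $\mathcal F$. Choose $D$, independently of $F$, with $\ord_{\mathcal P}D=A_\omega(\mathcal P)$. It is allowed by (\ref{weil.thm}.3). This proves (\ref{weil.thm}.5).

{\it Step 4: a log canonical place.} From now on $F$ is the geometric generic fiber of $\mathcal F\to T$, whose field of constants we identify with $\C$. Let $W\to F^\nu$ be a log resolution of $\omega$, $H$ and the linear systems spanned by $\mathcal H$ and by $\C+\mathcal H$. Let $h_1\in\mathcal H$ be general. Its polar divisor $H_1\leq H$ is nef and big Cartier, so the Khovanskii--Teissier inequality gives $H_1\cdot H^{k-1}\geq V^{1-1/k}$.

Let $\tau$ be the largest number such that
$$
A_\omega(w)+\delta w(H)+\tau w(h_1)\geq0\quad\mbox{for all $w$.}
$$
Equality holds at a prime divisor of $W$. Scale its valuation to get $b$ with $b(h_1)=-1$; then
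$$
A_\omega(b)+\delta b(H)=\tau .
\eqno{(\ref{weil.thm}.6)}
$$
We have $\tau H_1\leq\sum_{P\subset H}A_\omega(P)P+\delta H$. So (\ref{weil.thm}.4--5) give $0<\tau\leq2\delta V^{1/k}<1$.

Let $h_0\in H^0(W,m'H)$ be general, with $m'$ large and divisible. Put
$$
\omega'=h_0^{-\delta/m'}h_1^\tau\,\omega,\qquad\eta=h_1q^2\eta_0,\qquad G=2(\dv\eta+\red H+9H).
$$
By Bertini's theorem $A_{\omega'}\geq0$, and $A_{\omega'}(b)=0$. Every prime divisor of $W$ with $A_{\omega'}=0$ is a pole of $h_1$. Otherwise it would have $A_\omega=0$ and lie outside $H$, so it would be $X_0$; but $h_1$ vanishes there. Hence every nontrivial $w$ with $A_{\omega'}(w)=0$ has $w(h_1)<0$.

The form $\eta$ is holomorphic outside $H$ and $A_\eta(w)\geq-4w(H)$. So $G\geq10H$, and the assumptions of (\ref{set.say}) hold. The functions $\eta/\omega$ and $\eta/\omega'$ have poles bounded by $5H$. By (\ref{weil.thm}.5), $G\cdot H^{k-1}\leq20V$, so $\vol(G)\leq20^kV$ by the Khovanskii--Teissier inequality.

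{\it Step 5.} Apply (\ref{approx.thm}) to $\omega'$ and $b$, with error $\epsilon/8$. We get $j$ and $b'$. By (\ref{weil.thm}.4), if $c_1$ is large then
$$
jV^{1/k}\leq\epsilon T_k/100 .
$$
Use the estimates of (\ref{approx.thm}) for $A_\eta$ and for the nef divisors $-\dv(\eta/\omega)$, $H$ and $-\dv h_1$. Together with (\ref{weil.thm}.6) they give
$$
A_\omega(b')\leq j\tau+\tfrac{\epsilon}{4}\leq\tfrac\epsilon2,\qquad b'(H)\leq j\tau/\delta+1\leq T_k,\qquad b'(h_1)<0 .
$$
Thus $b'$ restricts to an integral valuation of $\C(Y)$ with $0<b'(\Lambda)\leq T_k/m<\theta$. In particular $b'(X_0)=0$. Let $w$ be its restriction to $\C(X)$. Then $w(L)=b'(y)+b'(\Lambda)$, so $\{w(L)\}=b'(\Lambda)$. Also $A_{X,\Delta}(w)\leq\epsilon/2$ by (\ref{weil.thm}.3).\qed

\begin{cor}\label{eps.cor}
In (\ref{weil.thm}), if $(X,\Delta)$ is $\epsilon$-lc, then $\sigma(L)\geq(2n/\epsilon)^{-cn^22^n}$.\qed
\end{cor}

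Next we take $L$ to be a multiple of a log canonical divisor. Then the two numbers in (\ref{weil.thm}.2) are tied by a congruence. For the induction we need this for generalized pairs. We use their basic theory, including dlt models, extraction of divisors, adjunction and the MMP, from \cite[Sec.~4]{bz} and \cite[Secs.~2--3]{bir19}.

\begin{defn}\label{level.defn}
A {\it pair of level $Q$} is a projective generalized lc pair $(Z,B+\M)$ together with a positive integer $p\leq Q$. The nef b-divisor $\M$ is fixed, not only its class, and its coefficient along every prime divisor over $Z$ must have denominator $\leq Q$. Put
$$
\Xi=p(K_Z+B+M_Z).
$$
Comparing coefficients on a resolution shows that, for integral $w$,
$$
pA(w)+w(\Xi)\quad\mbox{has denominator $\leq Q$.}
\eqno{(\ref{level.defn}.1)}
$$
A prime divisor $P\subset Z$ is {\it tame} if $B\geq\Delta_\Xi$ along $P$. The pair is {\it tame} if $B\geq\Delta_\Xi$. An ordinary lc pair with standard coefficients is tame of level 1.

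Suppose the pair is generalized klt and $H$ is ample. Taking a general member on a resolution, we find $\Delta\geq B$ with
$$
K_Z+\Delta\simq K_Z+B+M_Z+H\quad\mbox{and}\quad A/2\leq A_{Z,\Delta}\leq A .
\eqno{(\ref{level.defn}.2)}
$$
\end{defn}

\begin{lem}\label{sesh.lem}
Let $(Z,B+\M)$ be a tame generalized klt pair of level $Q$ and dimension $\leq s$. Let $0<\theta\leq1/4Q$. Assume that either
\begin{enumerate}
\item $L=\Xi$ is ample, or
\item $L=-\Xi$ is ample and all log discrepancies are $>\theta$.
\end{enumerate}
Then $\sigma(L)\geq\bigl(\theta/\Theta_s(1/4Q^2)\bigr)^2$.
\end{lem}

Proof. Otherwise, by (\ref{level.defn}.2) and (\ref{weil.thm}), there is an integral $w$ with $0<pA(w)\leq1/2Q$ and $0<\{w(L)\}\leq\theta$. In case (1), $pA(w)+\{w(L)\}$ lies strictly between $0$ and $1/Q$, contradicting (\ref{level.defn}.1). In case (2), (\ref{level.defn}.1) forces $pA(w)=\{w(L)\}\leq\theta$.\qed

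\begin{prop}\label{gap.prop}
Let $(Z,B+\M)$ be a pair of level $Q$ and dimension $\leq s$ with $\Xi\equiv0$. Let
$$
0<\gamma\leq\gamma_s(Q):=(2sQ)^{-cs^22^s}.
$$
Assume that every prime divisor $P\subset Z$ is tame or has $A(P)\leq\gamma$. Then no prime divisor $E$ over $Z$ has $0<A(E)\leq\gamma$.
\end{prop}

Proof. Use induction on $s$, and suppose that $E$ exists. Extract it on a $\Q$-factorial model whose other exceptional divisors are lc places. A $(K_Z+B+M_Z-\epsilon E)$-MMP ends with a Mori fiber space on which $E$ is relatively ample. Replace $Z$ by the geometric generic fiber. Now $E$ is ample, and all the divisors on $Z$ used below are numerically proportional to it.

Suppose first that $E$ contains an lc center. On a $\Q$-factorial dlt model, the birational transform of $E$ meets an exceptional lc place $S$. Let $q\leq Q$ be the denominator of the coefficient of $S$ in $\M$. Subtract from $\M$ a principal divisor divided by $q$, to make this coefficient $0$, and replace $p$ by $pq$. Tame divisors stay tame.

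Adjunction now gives a pair $(S,B_S+\M_S)$ of level $Q^2$ with $\Xi_S=\Xi|_S$. Indeed, on a suitable snc model, every coefficient of $\M_S$ is a coefficient of $\M$.

Let $P\subset S$ be a prime divisor. If $P$ lies on a divisor other than $S$ with $A\leq\gamma$, then $A_S(P)\leq\gamma$. Otherwise all divisors through $P$ are tame. In that case take the local cyclic cover on which $\Xi$ becomes Cartier. It is unramified along $S$ and its crepant boundary is effective. If $e$ is the ramification index of the induced cover of $S$ along $P$, then $eA_S(P)\leq1$ and $e\ord_P\Xi_S\in\Z$. So $P$ is tame.

A component $P$ of $E\cap S$ is not an lc center, so $0<A_S(P)\leq\gamma$. This contradicts the induction hypothesis, since $\gamma_s(Q)\leq\gamma_{s-1}(Q^2)$.

So $E$ contains no lc center. Let $L'=\sum A(P)P$, where the sum is over the prime divisors $P\subset Z$ with $A(P)\leq\gamma$. Since $-K_Z\equiv B+M_Z$, we have $L'\equiv-\lambda K_Z$ with $0<\lambda\leq2\gamma$. By Miyaoka--Mori \cite{mm}, $\sigma(-K_Z)\leq2s$. Hence $\sigma(L')\leq4s\gamma$.

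On a log resolution $Z'\to Z$, give coefficient $1$ to the exceptional divisors and to the divisors with $A\leq\gamma$, and keep the other coefficients. The resulting generalized log canonical divisor is $\equiv\sum A(P)P$, summed over these divisors. It contains a positive multiple of the pull back of $E$, so it is big.

Replace the coefficients $1$ by $1-\frac1r$, with $r$ large and divisible. We get a tame generalized klt pair of level $Q$ and of general type. Apply (\ref{sesh.lem}.1) to its canonical model. Its pluricanonical sections push forward to sections of multiples of a divisor numerically equivalent to $L'$. Comparing the jets that they separate at a very general point, we get
$$
p\,\sigma(L')\geq\bigl(4Q\,\Theta_s(1/4Q^2)\bigr)^{-2}.
$$
This contradicts $\sigma(L')\leq4s\gamma$ if the constant in $\gamma_s(Q)$ is large enough.\qed

\begin{cor}\label{exc.cor}
Let $(Z,B+\M)$ be a tame pair of level $Q$ and dimension $s$ such that $L=-\Xi$ is ample. Assume that $(Z,B+D+\M)$ is generalized klt for every effective $D\simq L/p$. Then $|\lfloor mL\rfloor|$ is birational for all $m\geq(2sQ)^{cs^22^s}$.
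\end{cor}

Proof. By (\ref{sesh.lem}.2) and the last claim of (\ref{weil.thm}), it is enough to show that all log discrepancies exceed $\gamma=\gamma_s(Q)$. Suppose that $a=A(E)\leq\gamma$.

By (\ref{level.defn}.2) we can extract $E$ on a $\Q$-factorial Fano type model $\pi:Z_1\to Z$. Let $t_0$ be the largest number such that $\pi^*L/p-t_0E$ is pseudo-effective. This class contains an effective divisor $D_1$. By assumption, $t_0<a$, and adding $t_0E+D_1$ to the crepant boundary gives a generalized klt Calabi--Yau pair.

Run a $(D_1-\epsilon E)$-MMP. There are only finitely many such programs, so one Mori fiber space works for a sequence $\epsilon\to0$. On it $D_1$ is vertical and $E$ is relatively ample. The geometric generic fiber is a pair of level $Q$ with $\Xi\equiv0$. All its prime divisors outside $E$ are tame, and $0<A(E)=a-t_0\leq\gamma$. This contradicts (\ref{gap.prop}).\qed
\medskip

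For $Q=1$, (\ref{exc.cor}) and (\ref{sesh.lem}.1) give our second main result.

\begin{thm}\label{tiger.thm}
Let $(X,B)$ be a projective klt pair of dimension $n$ with standard coefficients. Assume that either
\begin{enumerate}
\item $L=-(K_X+B)$ is ample and $(X,B)$ has no tiger, or
\item $L=K_X+B$ is big.
\end{enumerate}
Then $|\lfloor mL\rfloor|$ is birational for all $m\geq2^{cn^32^n}$, and $\vol(L)\geq2^{-cn^42^n}$.\qed
\end{thm}

\begin{rem}\label{sharp.rem}
For each $n\geq2$ and each of the two cases, \cite{tot} gives a weighted hypersurface with $B=0$ and $L=\mathcal O(1)$ whose smallest weight exceeds $2^{2^{n-1}}$. So the best bound $m_n$ in (\ref{tiger.thm}) satisfies
$$
\log_2\log_2m_n=n+O(\log n).
$$
\end{rem}

Finally we treat Fano varieties that have tigers. The first lemma is the extension theorem of Prokhorov and Shokurov \cite{ps01}.

\begin{lem}\label{ps.lem}
Let $(X,B)$ be a pair of dimension $n$ with standard coefficients.
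\begin{enumerate}
\item Assume that $(X,B)$ is klt, $-(K_X+B)$ is ample, and $(X,B+D)$ is not lc for some effective $D\simq-(K_X+B)$. Then $(X,B)$ has an $N$-complement with $N\leq N_{n-1}$.
\item Assume that $(X,B)$ is of Fano type over a curve germ. Then it has an $N$-complement with $N\leq N_{n-1}$ that has an lc place over the closed point.
\end{enumerate}
\end{lem}

Proof. In (2), pass to the anticanonical model and let $D$ be the special fiber. In both cases take the log canonical threshold of $D$, break the tie, and extract the unique lc place $S$. We get a plt pair $(X_1,\Gamma)$ with $-(K_{X_1}+\Gamma)$ ample and $\Gamma\geq S+B_1$. Here $B_1$ is the birational transform of $B$ with $S$ omitted.

The $-(K_{X_1}+S+B_1)$-MMP does not contract $S$. It ends with a plt pair $(X_2,S+B_2)$ such that $-(K_{X_2}+S+B_2)$ is nef and big, and big on $S$. The different on $S$ is klt with standard coefficients, so it has an $N$-complement with $N\leq N_{n-1}$. This complement extends to $X_2$ by \cite[4.4.1]{pro}.\qed

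\begin{say}[Bases of fibrations]\label{base.say}{\ }

Call $(X,B)$ {\it admissible} if it is lc with standard coefficients and $(X,\{B\})$ is of Fano type. Suppose that $B^+\geq B$ is lc and $K_X+B^+\simq0$. Then admissibility is preserved by birational contractions. It is also preserved by extracting lc places of $B^+$ and giving them coefficient $1$. For the latter, mix $B^+$ with a small multiple of a klt boundary as in (\ref{basic.defn}).

Let $(X,B)$ be admissible of dimension $n$. Let $f:X\to Z$ be a contraction with $s=\dim Z\geq1$ such that $-(K_X+B)$ is $\Q$-linearly equivalent to the pull back of a semiample divisor. Let $p$ be the index of $K_X+B$ on the generic fiber. Choose a $\Q$-divisor $\Xi$ on $Z$ with
$$
p(K_X+B)\sim f^*\Xi .
$$

For a prime divisor $P$ over $Z$, let $t_P$ be the log canonical threshold of its pull back over the generic point of $P$. It is the minimum of $A_{X,B}(v)$ over the valuations $v$ that restrict to $\ord_P$. On each model of $Z$ put $B_Z=\sum(1-t_P)P$ and $M_Z=\Xi/p-K_Z-B_Z$. By the canonical bundle formula \cite{amb, fg}, $(Z,B_Z+\M)$ is a generalized lc pair, with $A(P)=t_P$.
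\end{say}

The next argument follows \cite[6.3]{bir19}.

\begin{lem}\label{base.lem}
The pair $(Z,B_Z+\M)$ is tame of level $N_{n-s}$.
\end{lem}

Proof. Let $P\subset Z$ be a prime divisor. Take a divisor on $X$ that dominates $P$, with multiplicity $e$ in $f^*P$. If its coefficient in $B$ is $1$, then $t_P=0$. If the coefficient is $1-\frac1r$, then $t_P\leq1/er$ and $er\ord_P\Xi\in\Z$. So $P$ is tame.

Now let $P$ be a prime divisor on a resolution $Z'$ of $Z$. Fix $r>N_{n-s}$, and let $B_r$ be obtained from $B$ by replacing the coefficients $1$ with $1-\frac1r$. Then $(X,B_r)$ is of Fano type; let $\Gamma\geq B_r$ be as in (\ref{basic.defn}).

Take a log resolution of $X$ that maps to $Z'$. Put on it the horizontal part of $\Gamma$, together with the horizontal exceptional divisors with coefficient slightly less than $1$. By \cite{bchm} this pair has a good minimal model $X'\to Z'$. Its generic fiber is isomorphic in codimension 1 to that of $f$. With the horizontal part of $B_r$ as boundary, $X'$ is of Fano type over a neighborhood of the generic point of $P$.

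Cut $Z'$ by general hyperplanes to get a curve germ through a point of $P$. This changes neither $p$ nor $t_P$. By (\ref{ps.lem}.2) there is an $N$-complement $B^+$ with $N\leq N_{n-s}$ that has an lc place over $P$.

Since $N<r$, on the generic fiber we have $B^+\geq B$, hence $B^+=B$. In particular $p$ divides $N$. So $B^+$ differs from the crepant transform of $B$ by a multiple of the special fiber, and this multiple is $t_P$. It follows that $N(\ord_P\Xi/p+t_P)\in\Z$. Thus the coefficient of $P$ in $\M$ has denominator dividing $N$.\qed

\begin{prop}\label{index.prop}
Let $(X,B)$ be admissible of dimension $n\geq1$ with $K_X+B\simq0$. Then, for some $1\leq s\leq n$, the index of $K_X+B$ is at most
$$
(2sN_{n-s})^{cs^54^s}.
$$
\end{prop}

Proof. Extracting lc places and making birational contractions does not change the index. Among all the models obtained in this way, choose one with a contraction $f:X\to Z$ for which $s=\dim Z$ is positive and minimal. The identity map is allowed. Use the notation of (\ref{base.say}), and put $Q=N_{n-s}$ and $\gamma=\gamma_s(Q)$. Write $\Xi=\frac1I\dv\varphi$ with $I$ minimal. The index divides $pI$, so we need to bound $I$.

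Let $Z_1\to Z$ be a $\Q$-factorial dlt model. We claim that $(Z_1,\Delta_\Xi)$ is $\gamma$-lc. Its log discrepancies are at least those of the generalized pair, and the nonzero ones among the latter exceed $\gamma$ by (\ref{gap.prop}). An lc place is monomial along an snc stratum of $\lfloor B_{Z_1}\rfloor$. There the coefficients of $\Delta_\Xi$ are at most $1-1/Q$ by (\ref{level.defn}.1). This proves the claim.

The cover of $X$ obtained by adjoining $\varphi^{1/I}$ has branch divisor at most $\{B\}$, so it is of Fano type. It contracts onto the corresponding cover of $Z$, which is therefore of Fano type as well \cite[2.8]{ps09}. Hence $-(K_Z+\Delta_\Xi)$ is big. So the $(K_{Z_1}+\Delta_\Xi)$-MMP ends with a Mori fiber space $Z_2\to T$, and $(Z_2,\Delta_\Xi)$ is $\gamma$-lc.

We claim that $T$ is a point. Every exceptional divisor of $Z_1\to Z$ is the restriction of an lc place of $(X,B)$. Extract these places, to get $X_1\to X$. Every prime divisor of $Z_2$ is then dominated by a prime divisor of $X_1$. Let $D$ be the trace on $X_1$ of the pull back of an ample divisor on $T$. A section of a multiple of $D$ has no horizontal poles over $Z$, so it lies in $\C(Z)$. By the choice of $X_1$ it comes from $T$. Thus a $D$-MMP leads to a contraction onto $T$, and the claim follows from the minimality of $s$.

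So $Z_2$ has Picard number 1, and $H=-(K_{Z_2}+\Delta_\Xi)$ is ample. By (\ref{eps.cor}), every ample $\Q$-divisor $L$ with $\Delta_L\leq\Delta_\Xi$ has
$$
\sigma(L)\geq\sigma_0:=(2sQ)^{-cs^44^s}.
$$
In particular $H^s\geq\sigma_0^s$. Since $\sigma(H)\leq2s$, such an $L$ is numerically at least $(\sigma_0/2s)H$.

Let $\pi:\tilde Z\to Z_2$ be the cyclic cover of degree $I$ defined by $\varphi$. It is a klt Fano variety with $-K_{\tilde Z}=\pi^*H$. Measure slopes with respect to $\pi^*H$, normalized so that $\pi^*H$ has slope 1. Let $\mathcal E$ be the Harder--Narasimhan quotient of the tangent sheaf with the smallest slope $\mu$. It is Galois equivariant, so $\det\mathcal E=\mathcal O(\pi^*L)$ with $\Delta_L\leq\Delta_\Xi$.

The divisor $L$ is ample. Otherwise $\mathcal E$ has rank $r<s$, and $\mathcal O(-\pi^*L)\subset\Omega^{[r]}_{\tilde Z}$ is ample or torsion. The first case contradicts Bogomolov--Sommese vanishing \cite[7.2]{gkkp}. In the second case a quasi-\'etale cover of $\tilde Z$ carries a nonzero reflexive $r$-form. This is impossible, since the cover is klt and rationally connected \cite{zhang}, \cite[5.1]{gkkp}. Hence $\mu\geq\sigma_0/2s^2$.

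A standard jet argument now bounds the volume. For divisible $j$, filter the trivial bundle $H^0(\tilde Z,j\pi^*H)\otimes\mathcal O$ by the order of vanishing at the general point. On the smooth locus, the $i$th graded piece embeds in $S^i\Omega\otimes\mathcal O(j\pi^*H)$. So it has rank $r_i\leq\binom{i+s-1}{s-1}$ and slope at most $j-i\mu$. The total degree is $0$, so $\sum r_i(j-i\mu)\geq0$. Thus the pieces with $i\leq2j/\mu$ make up at least half of the total rank. Letting $j\to\infty$, we get
$$
I\sigma_0^s\leq(\pi^*H)^s\leq2(2/\mu)^s\leq2(4s^2/\sigma_0)^s.\qed
$$

We can now prove the main theorem.

\begin{thm}\label{main.thm}
There is an absolute constant $c$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$ with standard coefficients such that $-(K_X+B)$ is ample. Then $(X,B)$ has an $N$-complement for some $N\leq2^{2^{cn}}$.

In particular, for every klt Fano $n$-fold $X$ there are $N\leq2^{2^{cn}}$ and $D\in|-NK_X|$ such that $(X,\frac1ND)$ is log canonical.
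\end{thm}

Proof. We show that
$$
N_n\leq\max_{1\leq s\leq n}(2sN_{n-s})^{cs^54^s}.
\eqno{(\ref{main.thm}.1)}
$$
By induction this gives $\log_2N_n\leq C^n$ for a sufficiently large absolute constant $C$.

Passing to the anticanonical model, we only need to consider pairs as in the statement. By (\ref{ps.lem}.1) we may assume that $(X,B+D)$ is lc for every effective $D\simq-(K_X+B)$.

Consider the admissible pairs $(X',B')$, birational to $X$, such that $-(K_{X'}+B')$ is semiample and the following holds: for every effective $D'\simq-(K_{X'}+B')$, the crepant transform of $B'+D'$ on $X$ is at least $B$. All these pairs $(X',B'+D')$ are then lc. The pair $(X,B)$ itself qualifies. Choose $(X',B')$ so that the Iitaka dimension $s$ of $-(K_{X'}+B')$ is minimal. It is enough to find a complement of $(X',B')$.

If $s=0$, we are done by (\ref{index.prop}). Otherwise let $f:X'\to Z$ be the contraction defined by $-(K_{X'}+B')$. By (\ref{base.lem}) its base is a tame pair of level $N_{n-s}$, and $L=-\Xi$ is ample. We claim that it satisfies the assumption of (\ref{exc.cor}).

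If not, there is an effective $D'\simq-(K_{X'}+B')$ such that $(X',B'+D')$ has an lc place $v$ that is nontrivial on $\C(Z)$. Extract $v$, raise its coefficient to $1$, and run the MMP for the new anti-log-canonical divisor. The result is another pair of the kind considered above.

The effective members of its anti-log-canonical class correspond to those $D''\simq-(K_{X'}+B')$ with $v(D'')\geq A_{X',B'}(v)$. Since $(X',B'+D'')$ is lc, equality always holds. So $v$ is trivial on the subfield of $\C(Z)$ generated by the ratios of the corresponding sections. As $v$ is nontrivial on $\C(Z)$, this subfield has transcendence degree less than $s$. This contradicts the minimality of $s$ and proves the claim.

By (\ref{exc.cor}) there is a nonzero $h\in H^0(Z,\lfloor mL\rfloor)$ with $m\leq(2sN_{n-s})^{cs^22^s}$. Then
$$
B'+\tfrac1{mp}f^*(\dv h+mL)
$$
is an $mp$-complement of $(X',B')$. Since $p\leq N_{n-s}$, this proves (\ref{main.thm}.1).\qed

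\begin{rem}
Together with (\ref{sharp.rem}), this gives
$$
2^{2^{n-1}}<N_n\leq2^{2^{cn}}\quad\mbox{for $n\geq2$.}
$$
In the absence of tigers, (\ref{tiger.thm}) replaces $cn$ by $n+O(\log n)$. We expect the same in general, but do not prove it. The loss occurs at each passage to the base of a fibration.
\end{rem}

\end{document}
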